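\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\lx}{\log\langle x\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{center}
\rule{15cm}{1.5pt}\\[.5cm]
{\Large\bf A non-removable Cantor set\\[2mm] for stable minimal laminations}\\[.3cm]
\rule{15cm}{1.5pt}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct a Cantor set $\mathcal S\subset\R^3$ of Hausdorff dimension zero and a minimal lamination of $\R^3\setminus\mathcal S$ which extends across no point of $\mathcal S$. All its leaves are two-sided and stable. This disproves the Fundamental Singularity Conjecture of Meeks, P\'erez and Ros, and also the removable singularity conjecture for stable minimal surfaces, even in the embedded case. The lamination is obtained by doubling a catenoid infinitely many times. The doubling can be repeated because of an estimate for the index form on radial logarithmic cut-off functions.
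\end{abstract}

\section{Introduction}

A two-sided minimal surface $\Sigma$ in $\R^3$, with second fundamental form $A$, is \emph{stable} if
$$\int_\Sigma |A|^2\phi^2\le\int_\Sigma|\nabla\phi|^2$$
for every $\phi$ with compact support. This holds whenever $\Delta+|A|^2$ has a positive solution.

Complete stable surfaces are planes, by work of do Carmo--Peng \cite{dCP}, Fischer-Colbrie--Schoen \cite{FCS} and Pogorelov \cite{P}. Pogorelov's argument was developed by Colding--Minicozzi \cite{CM1}, Castillon \cite{Ca} and Espinar--Rosenberg \cite{ER}. It tests the inequality on radial functions. In \cite{ER} these are powers of a logarithm, and their energy is controlled by the growth of the area.

It is natural to ask how far completeness can be weakened. A surface is \emph{complete outside} a closed set $\mathcal S$ if every divergent path of finite length on it converges to a point of $\mathcal S$. Gulliver--Lawson \cite{GL} studied stable surfaces near an isolated singularity. Meeks, P\'erez and Ros \cite{MPR} proved that the closure of a stable surface which is complete outside a point is a plane, and they removed countable closed sets from stable laminations. Their removability results need no area bound, which is what makes them useful in applications (see \cite{So}). For stationary integral varifolds, which have locally finite area, a singular set of zero length is removable when the regular part is stable and embedded. This is due to Wickramasekera \cite{W}, after Schoen--Simon \cite{SS}.

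These results support the following conjectures (see \cite{MPR} and the list of problems in \cite{MP}). In both, $\mathcal S\subset\R^3$ is closed and $\mathcal H^1(\mathcal S)=0$.

\medskip
{\bf Fundamental Singularity Conjecture:} \emph{Every minimal lamination of $\R^3\setminus\mathcal S$ extends to a minimal lamination of $\R^3$.}

\medskip
{\bf Conjecture for stable surfaces:} \emph{The closure of a connected, embedded, stable minimal surface in $\R^3\setminus\mathcal S$ which is complete outside $\mathcal S$ is a plane.}

\medskip
Colding and Minicozzi \cite{CM2} showed that the first statement fails in a punctured ball. Their example is local, and its non-flat leaves spiral into a flat disk. As far as we know, both conjectures have remained open. We show that they are false.

\medskip
{\bf Theorem \ref{main}:}

{\it For every $p>1$ there are a Cantor set $\mathcal S\subset\R^3$ and a non-empty minimal lamination $\mathcal L$ of $\R^3\setminus\mathcal S$ such that
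\begin{itemize}
\item $\mathcal S$ has zero Hausdorff measure for the gauge $(\log 1/r)^{-p}$, and so it has dimension zero;
\item every leaf is embedded, two-sided, stable and complete outside $\mathcal S$;
\item every leaf has unbounded curvature near every point of $\mathcal S$.
\end{itemize}}

The logarithmic cut-off estimate says that holes of radius $t$ can make a surface stable only if there are at least of the order of $\log(1/t)$ of them on each sheet (Lemma \ref{cost}). We put that many holes on two circles around the neck of a catenoid. A positive Jacobi function $u$ then exists outside the holes, and the graphs of $\pm u$, joined through the holes by small catenoids, can be corrected to a minimal surface. We repeat this on all the new necks at once. The necks accumulate only on a Cantor set, and the functions $u$ make the leaves of the limit stable.

Radial test functions, which also appear in \cite{CM1,ER}, enter at the decisive point, Proposition \ref{signs}. There they show that the interaction between different necks, which need not be small, has a favorable sign.

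Doubling by catenoidal bridges goes back to Kapouleas--Yang \cite{KY}, and its description by singular Jacobi functions is Kapouleas' linearized doubling \cite{Ka}. Kapouleas--McGrath \cite{KM} doubled the catenoid once, with bridges on parallel circles. Balancing conditions for necks appear in Traizet \cite{T}, and an electrostatic energy for doublings in Chu--Stern \cite{CS}. We use these ideas, but we prove the gluing statements that we need, since they must be iterated without symmetry.

The paper is organized as follows. Section 2 contains notation and three elementary lemmas. In Section 3 we find the configuration of holes on the catenoid. Section 4 states the induction. In Section 5 we transplant the configuration to a surface with many necks, and in Section 6 we double that surface. Theorem \ref{main} is proved in Section 7.

\section{Preliminaries}

The letters $c,C$ denote positive absolute constants. We write $\langle x\rangle=(e^2+|x|^2)^{1/2}$, and $r$ is the distance to the vertical axis. The mean curvature is $H=\dv\nu$.

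We parametrize the unit catenoid $\mathcal C$ by $(\cosh s\cos\theta,\cosh s\sin\theta,s)$. Its Jacobi operator is $\sech^2s\,L_0$, where
$$L_0=\partial_s^2+\partial_\theta^2+q,\qquad q=2\sech^2s .$$
The radial solutions of $L_0w=0$ include
$$\tanh s,\qquad V=1-s\tanh s,\qquad W=\tanh s-V=s+O(se^{-2s})\quad(s\to+\infty).$$
In the Fourier modes $\pm1$ the solutions are $\sech s$ and $\sinh s+s\sech s$.

The first lemma explains the choice of scales.

\begin{lemma}\label{cost}
Let $\Sigma\subset\R^3$ be a properly immersed minimal surface whose area in each ball of radius $R$ is at most $\Theta R^2$. If $\Sigma$ is stable outside finitely many balls $B(x_j,r_j)$, $r_j\le 1/10$, then
$$\int_{\Sigma\setminus\bigcup B(x_j,\sqrt{r_j})}|A|^2\le C\Theta\sum_j\frac1{\log(1/r_j)} .$$
\end{lemma}

\begin{proof}
The function $2\log(|x-x_j|/r_j)/\log(1/r_j)$, truncated to $[0,1]$, has energy at most $C\Theta/\log(1/r_j)$. Test with the minimum of these functions and of a logarithmic cut-off at infinity.
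\end{proof}

To fix the position of a neck we use the functions $\Psi_e(x)=\langle x,e\rangle\eta(|x|)$, $e\in\R^3$, where $\eta$ is a smooth step function going from $1$ to $0$ on $[1,1+\epsilon]$. By symmetry $\int_{\mathcal C}\Psi_e=0$, and the bilinear form
$$\int_{\mathcal C}\partial_{e'}\Psi_e=\int_{\mathcal C}\langle\nu,e'\rangle\,\partial_\nu\Psi_e$$
has matrix ${\rm diag}(k_1,k_1,k_3)$. As $\epsilon\to0$, $-k_1$ has order $\epsilon^{-1/2}$ and $k_3$ has order $\epsilon^{1/2}$. Fix $\epsilon<1/5$ with $k_1k_3\ne0$. Then fix $\eps_0<1/100$ so that this persists when $\Psi_e$ is dilated by a factor in $[e^{-\eps_0},e^{\eps_0}]$. Put $Z_a=\cosh^2s\,\partial_\nu\Psi_{e_a}$, allowing such a dilation.

\begin{lemma}\label{cat}
Let $T\ge2$, and give $L^4$ and $W^{2,4}$ of the cylinder the weight $e^{(|s|-T)_+/2}$. For $F\in L^4$ and $z\in\R^2$ the problem
$$-L_0w+\sum_a\mu_aZ_a=F,\qquad \int wZ_a=z_a\qquad(a=1,2)$$
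has a solution, linear in the data, with $|\mu|+\|w\|_{W^{2,4}(|s|\le2T)}\le CT^C(\|F\|+|z|)$. If $a=3$ is included, there is a unique solution which is constant modulo $W^{2,4}$ on each end, and the corresponding bound holds on the whole cylinder.
\end{lemma}

\begin{proof}
On the modes $|l|\ge2$ we have $-L_0\ge2$, so the Green kernel decays faster than $e^{-|s-s'|}$. On the modes $\pm1$, the kernel and the cokernel are spanned by the horizontal translations, which pair non-degenerately with $Z_1,Z_2$. The radial mode is solved by variation of parameters, with at most linear growth. In the last statement $\mu_3$ makes the right-hand side orthogonal to $\tanh s$. A multiple of $V$ then removes the growth at both ends, and a multiple of $\tanh s$ gives the value $z_3$.
\end{proof}

The next lemma is Wa\.zewski's principle, used as in \cite{CZ}.

\begin{lemma}\label{crit}
Let $P$ be the product of a torus and of closed Euclidean balls $\{|y_a|\le r_a\}$, and let $\mathcal A$ be smooth on $P$. Suppose that on each face $\{|y_a|=r_a\}$ the outward derivative of $\mathcal A$ is either everywhere positive or everywhere negative. Then $\mathcal A$ has an interior critical point.
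\end{lemma}

\begin{proof}
The negative gradient flow can leave $P$ only through the negative faces, and it does so transversally. If every orbit left, the exit map would retract $P$ onto the union of these faces. The product of the corresponding balls would then retract onto its boundary, which is impossible. An orbit which stays in $P$ accumulates at a critical point.
\end{proof}

Finally, consider a function with logarithmic poles $p_j$ on a surface,
$$U=a_j\log d_j+A_j+B_j+o(d_j),$$
where $d_j$ is the distance to $p_j$ and $B_j$ is a linear form in normal coordinates. We say that $U$ is \emph{matched at scale $\eps$} if $t_j:=\eps a_j>0$ and $A_j=a_j\log(2/t_j)$ for all $j$. Then $\eps U=t_j\log(2d_j/t_j)+O(d_j)$, which is the asymptotic height of a catenoid of waist $t_j$. For fixed poles, the \emph{linearized matching condition} on a variation $\phi$ is
\begin{equation}\label{lm}
\phi=\dot a_j\big(\log(2d_j/t_j)-1\big)+O(d_j).
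\end{equation}
The \emph{force} of $U$ on a displacement $\dot p$ of the poles is $\F(U)[\dot p]=\sum_ja_jB_j(\dot p_j)$. It is quadratic in $U$. We write $\F'(U)\phi$ for its derivative with the poles fixed.

\section{A balanced configuration on the catenoid}

Let $m$ be large and odd. Let $E$ be the space of $y=(\sigma^+,\sigma^-,\vartheta^+,\vartheta^-)$, where the entries are real trigonometric polynomials of degree less than $m/2$ and $\vartheta^\pm$ have mean zero. We give $E$ the mean square norm, and call $E^0\simeq\R^2$ the subspace of constants. Given a height $s_m$ and two \emph{phases} $\theta_0^\pm\in\R/2\pi\mathbb Z$, we put $2m$ poles on $\mathcal C$ at
\begin{equation}\label{poles}
(s,\theta)=\big(\pm(s_m+\sigma^\pm(\theta_j^\pm)),\ \theta_j^\pm+\vartheta^\pm(\theta_j^\pm)\big),\qquad\theta_j^\pm=\theta_0^\pm+2\pi j/m .
\end{equation}
For $|y|\le m^{-C}$, the phases and $y$ are local coordinates on the space of all configurations. We identify $\dot y\in E$ with the displacement it induces.

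\begin{proposition}\label{model}
There are $s_m\in(0.9,1)$, $\gamma\in[c,C]$, $\kappa=\kappa(m)\in[e^{-Cm},e^{-cm}]$, an orthogonal splitting $E=E^0\oplus E^+\oplus E^-$, and a symmetric operator $\mathsf H$ preserving it, with
$$\mathsf H\ge c\ \text{ on }E^+,\qquad \mathsf H\le-c\ \text{ on }E^0\oplus E^-,$$
such that the following holds. For all phases and $|y|\le m^{-C}$ there is a solution $U_y$ of $L_0U=0$ with poles \eqref{poles}, matched at scale $m\kappa$ and smooth in the parameters. Put $\epsilon(y)=m^C(|y|^2+e^{-cm})$. Then:
\begin{enumerate}
\item $|ma_j-1|\le m^C(|y|+e^{-cm})$, and $U_y\ge c/m$ where all $d_j\ge\kappa$.
\item For $\pm s\ge2$ we have $U_y=\gamma W(|s|)+\beta^\pm(y)\tanh|s|+U_y^\perp$. The function $U_y^\perp$ has zero mean on circles, and it is $O(m^Ce^{-|s|})$ together with its derivatives in $(s,\theta,y)$. Moreover
$$|\beta(y)|\le C|y^0|+\epsilon(y),\qquad|d\beta_y(y^0)-\beta(y)|\le\epsilon(y).$$
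\item $\F(U_y)[\dot y]=\langle\mathsf Hy,\dot y\rangle+O(\epsilon(y)|\dot y|)$.
\item Suppose $\phi$ satisfies \eqref{lm}, is bounded at the ends, and solves $L_0\phi=F$ off the poles, with $F\in L^4$ of compact support. If $\dot U$ is the derivative of $U_y$ in the direction $\dot y$, then
$$\F'(U_y)\phi\,[\dot y]=\frac1{2\pi}\int F\dot U\,ds\,d\theta,\qquad\|\dot U\|_{L^{4/3}(|s|\le3)}\le m^C|\dot y| .$$
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1: an energy.} The map $\n=(\sech s\cos\theta,\sech s\sin\theta,\tanh s)$ identifies $\cosh^2s\,L_0$ with $\Delta+2$ on the unit sphere. For $z=\langle\n(p),\n(p')\rangle$ set
$$\Gamma(p,p')=\tfrac12z\log(1-z)+\tfrac12 ,\qquad\text{so that}\qquad(\Delta+2)\Gamma=2\pi\delta-\tfrac32z .$$
Near the diagonal $\Gamma=\log{\rm dist}_{\mathcal C}+R$, with $R$ symmetric and $C^1$. Put $U^\infty=-\gamma\Gamma(\cdot,+\infty)-\gamma\Gamma(\cdot,-\infty)$. The solutions with poles $p_j$ which equal $\gamma|s|+O(1)$ at the ends are
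\begin{equation}\label{ansatz}
U=\sum_ja_j\Gamma(\cdot,p_j)+U^\infty+\langle v,\n\rangle,\qquad v\in\R^3,\qquad\sum_ja_j\n(p_j)=0 .
\end{equation}
Define
\begin{align*}
\Phi(a,v,p)={}&\sum_ja_j\big(U^\infty+\langle v,\n\rangle\big)(p_j)+\frac12\sum_{i\ne j}a_ia_j\Gamma(p_i,p_j)\\
&+\frac12\sum_ja_j^2\Big(R(p_j,p_j)-\log\frac2{m\kappa a_j}-\frac12\Big).
\end{align*}
Then $\partial_v\Phi=0$ is the constraint in \eqref{ansatz}, $\partial_a\Phi=0$ is the matching condition, and $\partial_p\Phi=\F(U)$.

\medskip
{\bf Step 2: a symmetric critical point.} On $[0.9,1]$ the functions $V,W$ are positive and $\log(VW)$ is strictly concave. The pair $(W'/W,-V'/V)$ is approximately $(4.55,3.25)$ at $0.9$ and $(3.06,4.96)$ at $1$. So $VW$ has a unique critical point $s_0$ there. Put
$$h(s)=\Big(\frac{W'}W-\frac{V'}V\Big)^{-1},\qquad h_0=h(s_0)=\frac{V}{2|V'|}(s_0).$$
On this interval $q<1$, $V\le0.36$ and $|V'|\ge1$. Hence $h_0\le0.18$.

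Take zero phases, $y=0$, $a_j=1/m$, $v=0$ and $\gamma=h(s_m)/W(s_m)$. The mean $\bar U$ of $U$ on circles is even, and $\bar U'$ jumps by $1$ at $s_m$. Thus $\bar U=\gamma W(|s|)$ outside the rings and $\bar U=h(s_m)V/V(s_m)$ between them. By symmetry $B_j(\partial_\theta)=0$. By convergence of Riemann sums, on the upper ring
$$A_j=h(s_m)+o(1),\qquad B_j(\partial_s)=\tfrac12h\,(\log VW)'(s_m)+o(1),$$
uniformly in $s_m$. Choose $s_m\to s_0$ with $B_j=0$, and put $\kappa=2e^{-mA_j}$. This gives a critical point of $\Phi$.

\medskip
{\bf Step 3: the Hessian.} At this point the Hessian splits according to the parity in $s$ and the Fourier mode $l$, where we may take $0\le l<m/2$. On the upper ring write
$$(m\dot a_j,\dot\theta_j,\dot s_j)=(\alpha,\vartheta,\sigma)e^{il\theta_j},$$
with $\vartheta=0$ if $l=0$. The variable $v$ occurs only in the odd block $l=0$ and in the even block $l=1$.

Near the ring, subtract from $\Gamma$ the flat kernel $\log|2\sinh\frac12(s-s'+i\theta-i\theta')|$. The second derivatives of the remainder have only a logarithmic singularity. Its contributions, like those of the other ring, are therefore Riemann sums which are bounded uniformly in $l$ and converge for fixed $l$. The flat kernel contributes to the variations of $A_0$, $B_0(\partial_\theta)$ and $B_0(\partial_s)$, respectively,
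\begin{equation}\label{sums}
\begin{gathered}
\frac\alpha m\sum_{j=1}^{m-1}\cos(l\theta_j)\log\Big(2\sin\frac{\theta_j}2\Big)+i\vartheta\frac{m-2l}{2m},\\
-i\alpha\frac{m-2l}{2m}-\vartheta\frac{l(m-l)}{2m},\qquad\qquad\sigma\frac{l(m-l)}{2m}.
\end{gathered}
\end{equation}
Summation by parts shows that the coefficient of $\alpha$ in the variation of $A_0$ tends to $0$ as $l\to\infty$, uniformly in $m>2l$. So for $l\ge l_0$ and $m$ large, the diagonal entries of the block are a number close to $-h_0$ and $\mp l(m-l)/2m+O(1)$, while the other entries are bounded. These blocks and their $\alpha\alpha$ entries have uniformly bounded inverses.

For fixed $l$ we let $m\to\infty$. The variation of $U$ becomes $\dot U(s)e^{il\theta}$, a bounded solution away from $\pm s_0$, with jumps
$$[\dot U]=-\sigma,\qquad[\dot U']=\alpha-il\vartheta\qquad\text{at }s_0 .$$
Let braces denote the mean of the two limits at $s_0$. By \eqref{sums} and the convergence of the remainder, the variations of the matching condition and of the two components of $B_0$ tend to
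\begin{equation}\label{limit}
\{\dot U\}-h_0\alpha,\qquad il\{\dot U\},\qquad\{\dot U'\}-qh_0\sigma .
\end{equation}
Here we used $\{\bar U'\}=0$ and $\bar U''=-q\bar U$; all functions are now evaluated at $s_0$. Write $\dot U'=-D_+\dot U$ on the outer side and $\dot U'=D_-\dot U$ on the inner side, and put $D=D_++D_-$. The explicit solutions of Section 2 give
$$\begin{array}{c|c|c|c|c}
l=0\text{ even}&l=0\text{ odd}&l=1\text{ even}&l=1\text{ odd}&l\ge2\\ \hline
D=\frac{V'}V-\frac{\tanh'}{\tanh}<0&D=0&D=0&D=2/|V'|&D\ge\sqrt2
\end{array}$$
where the last entry follows from $l^2-q\ge2$. In all cases $1+h_0D>0$; in the first one it equals $h_0/(W\tanh s_0)$.

If $\sigma=\vartheta=0$ and the first expression in \eqref{limit} vanishes, then $(1+h_0D)\alpha=0$. Hence $\dot U=0$ and $\dot v=0$. So the Hessian in $(a,v)$ is invertible.

Suppose $l\ne0$ and all three expressions vanish. Then $\{\dot U\}=\alpha=0$ and $(D/4-qh_0)\sigma=0$. The coefficient is $-qh_0<0$ for $l=1$ even. It is $(1-qV)/(2|V'|)>0$ for $l=1$ odd, and it is positive for $l\ge2$. So $\sigma=0$, then $\dot U=0$, and finally $\vartheta=0$ and $\dot v=0$. These blocks are invertible.

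For $l=0$, matching gives $(1+h_0D)\alpha=\frac12(D_+-D_-)\sigma$. The last expression in \eqref{limit} becomes
$$\Big(\frac D4-qh_0-\frac{h_0(D_+-D_-)^2}{4(1+h_0D)}\Big)\sigma ,$$
and the coefficient is negative for both parities.

Let $\mathsf H$ be the Schur complement of the $(a,v)$ block. We have shown that $\mathsf H\le-c$ on $E^0$ and that $\mathsf H$ has a uniformly bounded inverse on $(E^0)^\perp$. Let $E^\pm$ be its positive and negative subspaces there.

\medskip
{\bf Step 4: conclusion.} Write $ma_j-1$ also as a trigonometric polynomial evaluated at $\theta_j^\pm$. The kernel between the two rings is analytic in a fixed strip. So a change of phases changes the first and second derivatives of $\Phi$ at the above point only by $O(e^{-cm})$. The third derivatives are $O(m^C)$. The implicit function theorem solves $\partial_{a,v}\Phi=0$ and gives 3 and the bound on $a_j$. It also gives 2, because the mean of \eqref{ansatz} on circles depends to first order only on $y^0$.

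Where all $d_j\ge m^{-2}$ we have $U_y=\bar U+o(1)$. Where $d_j\le m^{-2}$ we have $U_y=a_j\log(2d_j/t_j)+O(d_j\log m)$. This proves 1.

For 4, add $\frac\eps{2\pi}\int FU$ to $\Phi$, with $U$ given by the formula in \eqref{ansatz}. The critical points in $(a,v)$ now describe the matched solutions of $L_0U=\eps F$, and $\partial_p\Phi$ is still the force. The identity is the equality of the mixed derivatives in $\eps$ and $y$ of the critical value. The bound holds because $\dot U$ has singularities of order $1/d_j$.
\end{proof}

\begin{remark}
The phases are not controlled, because the energy depends on them only to exponentially small order. We shall keep them as parameters and select them by Lemma \ref{crit}. This is why the next section deals with families of constrained surfaces.
\end{remark}

\section{Families of constrained minimal surfaces}

Fix an integer $N\ge2$ and a large odd $m_0$, and put
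$$m_{k+1}=m_k^N,\qquad\tau_0=e^{-m_0},\qquad\tau_{k+1}=\kappa(m_{k+1})\tau_k,\qquad\Lambda_k=\exp(m_k^{3/4}).$$
Then $cm_k\le\log(1/\tau_k)\le Cm_k$. For any given $C$, if $m_0$ is large,
\begin{equation}\label{scales}
m_{k+1}^C\le\Lambda_k,\qquad\Lambda_k^C\le\tau_k^{-1},\qquad\tau_k^{-C}\le\Lambda_{k+1}\qquad\text{for all }k.
\end{equation}
We use this for finitely many absolute values of $C$. We write $\tau=\tau_k$, $\Lambda=\Lambda_k$ and $T=\frac15\log(1/\tau)$.

Let $P$ be the product of a torus and closed balls, and let $J_0,\dots,J_k$ be finite sets of \emph{necks}. We consider the following data, depending smoothly on $\xi\in P$: a connected properly embedded surface $\Sigma\subset\R^3$, and for each neck $j$ a center $x_j$, an orthonormal frame $e_j^1,e_j^2,e_j^3$, and multipliers $\lambda_j^a$. The set $J_0$ has one element, with center $0$, the standard frame, and $a=1,2,3$. For all other necks $a=1,2$. With $\iota=(j,a)$, put
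$$\psi_\iota(x)=\tau_i^{-1}\Psi_{e_j^a}\big((x-x_j)/\tau_i\big)\quad(j\in J_i),\qquad f=\sum_\iota\lambda_\iota\psi_\iota .$$
The equations for a critical point of the area under the constraints $\int\psi_\iota=0$ are
\begin{equation}\label{eq}
\mathcal E:=(1+f)H+\partial_\nu f=0,\qquad\int_\Sigma\psi_\iota=0 .
\end{equation}
Their linearization, under a normal variation $w$ and a variation $\mu$ of $\lambda$, is
$$\mathcal P(w,\mu)=\Big(-Lw+\sum_\iota\mu_\iota Z_\iota,\ \Big(\int_\Sigma wZ_\iota\Big)_\iota\Big),\qquad Z_\iota=\partial_\nu\psi_\iota+H\psi_\iota,$$
$$Lw=\dv\big((1+f)\nabla w\big)+\big((1+f)|A|^2-H\partial_\nu f-D^2f(\nu,\nu)\big)w .$$

Let $\rho$ be the distance in $\R^3$ to the centers of $J_k$. We use the norms
$$\|F\|_Y^4=\int_\Sigma\langle x\rangle^2\,|\rho^2F|^4\rho^{-2},\qquad\|w\|_X=\sup|w|+\|\rho^{-1}\nabla w\|_Y+\|\nabla^2w\|_Y .$$
On a catenoidal or planar end, $X$ consists of the constants plus the functions which decay like $r^{-1/2}$ in scale invariant $W^{2,4}$. Hence $L:X\to Y$ and $\mathcal P$ are Fredholm of index zero. It is understood that the normal velocities of our families lie in $X$ and depend continuously on $\xi$.

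\begin{definition}
These data are a \emph{stage of order $k$} if the following hold for every $\xi$.
\begin{itemize}
\item[(S1)] For $i<k$, the set $J_{i+1}$ consists of $2m_{i+1}$ children of each $j\in J_i$. Their centers are at distance between $1.5\tau_i$ and $2\tau_i$ from $x_j$, and at least $\tau_i/m_{i+1}$ apart. The first $\xi$-derivatives of the centers and frames are at most $\Lambda$. For $j\in J_i$, $|\lambda_j^a|\le\sum_{h=i}^k\tau_h^{3/2}$.

\item[(S2)] Equations \eqref{eq} hold, and $\|\mathcal P^{-1}\|\le\Lambda$.

\item[(S3)] We have $\rho|A|\le\Lambda$, and the normal tube of radius $\tau^2\lx$ is embedded. The part of $\Sigma$ in $\{r\le\Lambda\}$ is compact, with $\int\rho^{-2}\le\Lambda$. The rest consists of $2^{k+1}$ graphs $g=g_1\log r+g_2+o(1)$, where the numbers $g_1$ are independent of $\xi$ and have sum zero. Both $r|\nabla g|$ on the ends and $|x_3|/\lx$ on $\Sigma$ are at most $\sum_{h\le k}\tau_h^{1/2}$.

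\item[(S4)] For $i\in J_k$, the ray from $x_i$ in the direction $e_i^1$ first meets $\Sigma$ at a distance $\varrho_i\tau$, with $|\log\varrho_i|\le\eps_0(1-2^{-k})$. In $B(x_i,\tau^{3/4})$, $\Sigma$ is a normal graph over the catenoid with this center, frame and waist. The $(s,\theta)$-derivatives of the graph function up to order $6$ are at most $\tau^{1/2}\rho$.

\item[(S5)] Outside the cores $\{|s|<2\}$ of the necks of $J_k$ there is a function $\omega\ge\Lambda^{-1}\lx$, equal to $\varrho_iW(|s|)$ for $2\le|s|\le T$ on the neck $i$, with
$$\|L\omega\|_Y\le\tau^{1/6},\qquad\|\omega-\gamma_k\lx\|_X\le\Lambda .$$
The constant $\gamma_k\in(0,\Lambda]$ is independent of $\xi$.

\item[(S6)] Let $\Omega=\sum_\iota\lambda_\iota\int_\Sigma d_\xi\psi_\iota$, a one-form on $P$. On each face of $P$, its value on the radial field of the corresponding ball has constant sign and modulus at least $\tau^3$. Let $M=(\int_\Sigma\partial\psi_\iota)$, where $\partial$ runs over the coordinate derivatives of $P$ and of $\R^3$. Then $M$ is square and $\|M^{-1}\|\le\Lambda$.
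\end{itemize}
\end{definition}

The catenoid $\tau_0\mathcal C$, with $P$ a point, $\lambda=0$ and $\omega=W(|s|)$, is a stage of order $0$. Indeed, Lemma \ref{cat} gives $\|\mathcal P^{-1}\|\le m_0^C$.

\begin{proposition}\label{minimal}
In every stage there is a $\xi$ with $\lambda(\xi)=0$.
\end{proposition}

\begin{proof}
By \eqref{eq} and the first variation formula, the differential of
$${\rm Area}(\Sigma\cap\{r\le R\})-2\pi\sum_{\rm ends}g_1g_2$$
tends uniformly to $\Omega$ as $R\to\infty$. So $\Omega$ is exact, and by Lemma \ref{crit} it vanishes at some $\xi$. The first variation under translations shows that $\int_\Sigma Df$ is the total flux of the ends, which is zero by (S3). Thus $M\lambda=0$ at $\xi$.
\end{proof}

The next two sections prove the inductive step.

\begin{theorem}\label{step}
Let $m_0$ be large. Given a stage of order $k$, there is a stage of order $k+1$, whose parameter space is $P$ times further factors, with the same old centers and frames, and such that:
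\begin{itemize}
\item the old multipliers change by at most $\tau_{k+1}^{3/2}$;
\item outside the balls of radius $\tau_{k+1}^{1/10}$ about the new centers, the new surface consists of two normal graphs over $\Sigma$, of functions bounded by $\tau_{k+1}^{1/2}\lx$ together with three derivatives;
\item outside these balls, the operator $L$ of $\Sigma$ has a positive solution.
\end{itemize}
\end{theorem}

\section{A stability inequality and the position of the new necks}

Put $m=m_{k+1}$ and $t=\tau_{k+1}=\kappa\tau$. \emph{In this section $\lesssim$ and $O(\cdot)$ allow a factor $\Lambda^C$.} By \eqref{scales}, such factors absorb powers of $m$ and of the number of necks, and they are absorbed by any fixed positive power of $\tau$.

For each $i\in J_k$ take two phases and a vector $y_i\in E$. The new parameter space $P'$ is the product of $P$, the torus of phases, and the three balls
$$|y^0|\le\tau^{1/8},\qquad|y^+|\le\tau^{1/12},\qquad|y^-|\le\tau^{1/12},$$
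where $y=(y_i)_i$. Thus $\epsilon(y_i)\lesssim\tau^{1/6}$. In the coordinates of (S4), formula \eqref{poles} gives points $p_j\in\Sigma$, $j\in J_{k+1}$. These are the new centers. We take $e_j^3=\nu(p_j)$, and $e_j^1$ in the direction of $\partial_\theta$. Note that $f=0$ near the $p_j$.

Let $\chi$ be a cut-off equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For a child $j$ of $i$ put
$$\delta_j=\frac{\varrho_i\tau}{10m},\qquad G_j=\chi(d_j/\delta_j)\log(d_j/\delta_j).$$
We work with functions $\phi=w+\sum a_jG_j$, normed by $\|\phi\|=\|w\|_X+\max|a_j|$, and we compute $L\phi$ off the poles. Define $G_j^0$ on $\mathcal C$ in the same way, with radius $1/(10m)$. We \emph{transplant} functions between $\mathcal C$ and the neck $i$ by keeping $w$ and $a_j$ and exchanging $G_j^0$ with $G_j$. This preserves the force. By (S1) and (S4), on $|s|\le T$ it identifies $(\varrho_i\tau\cosh s)^2L\phi$ with $L_0\phi$, up to $O(\tau^{1/2}\|\phi\|)$ in $L^4$.

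Let $\zeta(s)$ be even and smooth, equal to $1$ for $|s|\le3$ and to $0$ for $|s|\ge T-1$, with $|\zeta'|\le2/T$ and $|\zeta''|\le C$. Since $|s|$ is essentially the logarithm of the distance to the center, $\zeta$ is a radial logarithmic cut-off. For $\Xi=\zeta\tanh|s|$ we have
\begin{equation}\label{logcut}
-\int_{s\ge2}\Xi\,L_0\Xi=\int_{s\ge2}(\zeta')^2\tanh^2s\le\frac CT .
\end{equation}
Let $\zeta_1$ be a cut-off equal to $1$ for $|s|\le T-1$ and to $0$ for $|s|\ge T$.

Define $\tilde U$ to be the transplant of $\varrho_iU_{y_i}$ on the core of the neck $i$,
$$\tilde U=\varrho_i\big(\gamma W(|s|)+\beta^\pm(y_i)\,\Xi+\zeta_1U_{y_i}^\perp\big)\qquad\text{for }2\le\pm s\le T,$$
and $\tilde U=\gamma\omega$ elsewhere. This function is matched at scale $mt$; call its waists $\tilde t_j$. Since $e^{-T}=\tau^{1/5}$,
\begin{equation}\label{resid}
L\tilde U=F_0+O(\tau^{1/6})\ \text{ in }Y,\qquad\|F_0\|_Y\lesssim\tau^{1/8},
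\end{equation}
where $F_0\,dA=\varrho_i\beta^\pm(y_i)L_0\Xi\,ds\,d\theta$ for $2\le\pm s\le T$, and $F_0=0$ elsewhere. Let $\Sigma^*$ be the complement of the holes $\{d_j<e\tilde t_j/2\}$. On $\Sigma^*$ we have $\lx\lesssim\tilde U\lesssim\lx$.

\begin{lemma}[Stability inequality]\label{stab}
If $\phi$ satisfies \eqref{lm} with the waists $\tilde t_j$, then
\begin{equation}\label{ineq}
\int_{\Sigma^*}(1+f)\tilde U^2\big|\nabla(\phi/\tilde U)\big|^2=-\int_\Sigma\phi L\phi+O(\tau^{1/8}\|\phi\|^2).
\end{equation}
Moreover, $L\phi\in Y$ and the constant terms by which \eqref{lm} fails can be prescribed arbitrarily. The solution $\phi$ is unique, and $\|\phi\|$ is $\lesssim$ the norm of the data.
\end{lemma}

\begin{proof}
Integrate over $\Sigma^*$ the identity
$$\dv\Big((1+f)\frac\phi{\tilde U}(\tilde U\nabla\phi-\phi\nabla\tilde U)\Big)=(1+f)\tilde U^2\big|\nabla(\phi/\tilde U)\big|^2+\phi L\phi-\phi^2\frac{L\tilde U}{\tilde U}.$$
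There is no term at infinity, because $\phi/\tilde U\to0$ there. By \eqref{lm}, $|\phi|\lesssim\kappa\|\phi\|$ on the boundaries of the holes. So these boundaries, and the holes themselves, contribute $O(\kappa\|\phi\|^2)$. Together with \eqref{resid} this gives \eqref{ineq}.

On an end, let $\bar g$ be the mean of $\phi/\tilde U$ on circles, as a function of $z=\log r$. It tends to zero, so $\bar g(z_1)^2\le z_1^{-1}\int_{z_1}^\infty z^2(\bar g')^2$. By (S3), the connected set
$$K=\{r\le\Lambda^2\}\setminus\bigcup_j\{d_j<\delta_j/4\}$$
is covered by $O(1)$ graphical disks of radius $\Lambda^{-C}\rho$, with definite overlaps. Chaining the Poincar\'e inequalities of these disks, starting from an end, we get
$$\int_K\phi^2\rho^{-2}\lesssim\|L\phi\|_Y\|\phi\|+\tau^{1/8}\|\phi\|^2 .$$

Interior estimates now control $\phi$ inside $K$. On the ends, $L$ is a small perturbation of the flat Laplacian, so $\phi$ is controlled there by its boundary values and by $L\phi$. The same is true of $w$ on the disk $\{d_j<2\delta_j\}$, where $Lw=L\phi-a_jLG_j$, up to a term $C|a_j|$. But \eqref{lm} says that
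$$w(p_j)=a_j\big(\log(2\delta_j/\tilde t_j)-1\big),$$
and the last factor is at least $cm$. So $a_j$ is controlled too. Altogether $\|\phi\|^2\lesssim\|L\phi\|_Y\|\phi\|+\tau^{1/8}\|\phi\|^2$, that is, $\|\phi\|\lesssim\|L\phi\|_Y$.

Constant terms in \eqref{lm} are removed by subtracting multiples of $\chi(d_j/\delta_j)$. The problem has index zero, so existence follows from uniqueness.
\end{proof}

\begin{proposition}\label{signs}
There is a solution $U$ of $LU=0$ with poles $p_j$, matched at scale $mt$ and smooth on $P'$, with $\|U-\tilde U\|\lesssim\tau^{1/8}$. On the three new faces of $P'$ we have, respectively,
$$\F(U)[y^0]\le-c|y^0|^2,\qquad\F(U)[y^+]\ge c|y^+|^2,\qquad\F(U)[y^-]\le-c|y^-|^2 .$$
\end{proposition}

\begin{proof}
Let $\phi$ solve $L\phi=-F_0$ and \eqref{lm}, so that $\|\phi\|\lesssim\tau^{1/8}$. The only non-linearity in the problem for $U$ is the term $a_j\log a_j$ in the matching condition. By Lemma \ref{stab} and the contraction principle there is a locally unique solution
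$$U=\tilde U+\phi+O(\tau^{1/6}).$$
It is smooth in the parameters by the implicit function theorem. By Proposition \ref{model},
\begin{equation}\label{force}
\F(U)[\dot y]=\sum_i\varrho_i^2\langle\mathsf Hy_i,\dot y_i\rangle+\F'(\tilde U)\phi\,[\dot y]+O(\tau^{1/6}|\dot y|).
\end{equation}
The middle term is $O(\tau^{1/8}|\dot y|)$. This settles the faces $|y^\pm|=\tau^{1/12}$.

On the face $|y^0|=\tau^{1/8}$ the middle term may be the largest, so we need its sign. Write $\beta=\beta^\pm(y_i)$. On each neck apply part 4 of Proposition \ref{model} to the transplant of $\zeta_1\phi$, with $\dot y=y_i^0$. Up to $O(\tau^{1/2})$, the function $L_0(\zeta_1\phi)$ vanishes on the core and equals the radial function $-\varrho_i\beta L_0\Xi$ for $2\le|s|\le T-1$. For larger $|s|$, the non-radial part of $\dot U$ is $O(\tau^{1/5}|y^0|)$. By part 2, therefore,
$$2\pi\,\F'(\tilde U)\phi\,[y^0]=\sum_{i,\pm}\varrho_i\beta\int_{\pm s\ge2}\tanh|s|\;L_0(\zeta_1\phi)+O(\tau^{1/6}|y^0|).$$
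Split $\tanh|s|=\Xi+(\tanh|s|-\Xi)$. The second piece vanishes for $|s|\le3$, so we can integrate it by parts. With the same error, the sum becomes
$$-\sum_{i,\pm}\varrho_i^2\beta^2\int_{\pm s\ge2}\Xi L_0\Xi-\int_\Sigma\phi F_0\ \le\ \frac CT|y^0|^2+\int_\Sigma\phi L\phi ,$$
where we used \eqref{logcut}, and $C$ is absolute. By \eqref{ineq}, the last integral is at most $O(\tau^{1/8}|y^0|^2)$. Since $T$ is large and $\mathsf H\le-c$ on $E^0$, \eqref{force} gives the result.
\end{proof}

\section{Doubling}

We now prove Theorem \ref{step}. \emph{In this section $\lesssim$ and $O(\cdot)$ allow a factor $\tau^{-C}$.} Such factors absorb powers of $\Lambda$ and of $\log(1/t)$. They are at most $\Lambda_{k+1}$, and they are absorbed by any fixed positive power of $t$. By elliptic regularity, $A$ and any fixed number of its derivatives are $O(1)$ on $\Sigma$, with the decay of a catenoid on the ends. Primes refer to the new stage; in particular $\rho'$ is the distance to the points $p_j$.

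Put $u=mt\,U$. In normal coordinates $z$ at $p_j$, with $d=|z|$,
\begin{equation}\label{exp}
u=t_j\log(2d/t_j)+\langle b_j,z\rangle+O(td^{3/2}),\qquad|b_j|\lesssim t,\qquad|t_j/(\varrho_it)-1|\le\tau^{1/13}.
\end{equation}
The expansion may be differentiated, by interior estimates on annuli. Where all $d_j\ge2t$ we have $t\lx\lesssim u\lesssim t\lx$. The logarithmic growth of $u$ on every end is $mt\gamma\gamma_k$, which does not depend on the parameters. By perturbation, the solvability in Lemma \ref{stab} also holds with the waists $t_j$.

\medskip
{\bf The approximate solution.} Let $S$ consist of the normal graphs of $\pm u$ where all $d_j\ge2t^{2/3}$, and of the normal graphs of $\pm t_j\,{\rm arccosh}(d_j/t_j)$ for $t_j\le d_j\le t^{2/3}$. In between we interpolate with a cut-off. By \eqref{exp}, the two functions differ there by $O(t^{5/3})$ in scale invariant norms. The surface $S$ is smooth and connected. We keep the old multipliers and set the new ones equal to zero. We claim that
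\begin{equation}\label{err}
\|\mathcal E(S)\|_{Y'}+\max_\iota\Big|\int_S\psi_\iota\Big|\lesssim t^{5/3}.
\end{equation}

For a normal graph $g$ of small slope,
$$|\mathcal E+Lg|\lesssim g^2+|\nabla g|^2+(|g|+|\nabla g|^2)|\nabla^2g| ,$$
and on the ends the quadratic terms carry the decaying factors $A$ or $\nabla A$. For $g=\pm u$ this gives $\rho'^2|\mathcal E|\lesssim t^2+t^3/\rho'^2$, with decay $r^{-2}\log r$ at infinity.

For $2t_j\le d\le2t^{2/3}$, $\mathcal E$ differs from the mean curvature of the Euclidean graph of $g(z)$ by
$$O\big(|g|+d|\nabla g|+|\nabla g|^2+(d^2+|g|)|\nabla^2g|\big)=O(t+t^2/d^2).$$
That mean curvature is zero on the catenoid, and it is $O(t^{5/3}/d^2)$ in the interpolation region. For $d\le2t_j$ we have $|\mathcal E|\lesssim1$.

The new constraints hold up to $O(t^2)$, since $S$ is $O(t^2)$-close to a catenoid near each new waist. So do the old ones, since the terms linear in $\pm u$ cancel. This proves \eqref{err}.

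\begin{lemma}\label{inv}
The operator $\mathcal P_S$ is invertible, and $\|\mathcal P_S^{-1}\|\lesssim1$.
\end{lemma}

\begin{proof}
The index is zero, so it suffices to construct a right inverse of norm $O(1)$ up to an error $O(t^{1/3})$. Over $\{d_j\le3\tau^3\}$, parametrize $S$ by $z=t_j\cosh s\,e^{i\theta}$. Comparing coefficients in scale invariant form, we have
\begin{align}
d^2L_S&=L_0+O(d^2+t^{1/3})&&\text{for }d\le3\tau^3,\label{c1}\\
\rho'^2L_S&=\rho'^2L+O(t\lx/\rho')&&\text{for }\rho'\ge t^{5/6}.\label{c2}
\end{align}
Take data $(F,z)$ of norm one.

First, on each new neck, apply Lemma \ref{cat} to the restriction of $d^2F$ to $\{d\le\tau^3\}$ and to the two prescribed constraint values. Cut off the solution between $d=2\tau^3$ and $d=3\tau^3$. By \eqref{c1}, what remains of $F$ is an error $O(t^{1/3})$ plus a function supported where all $d_j\ge t^{1/6}$. The factor $d^2$ in \eqref{c1} shows that the restrictions $F_\pm$ of this function to the two sheets have norm $O(1)$ in the space $Y$ of $\Sigma$.

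The normal of $S$ is close to $\pm\nu$ on the two sheets. Using (S2) and Lemma \ref{stab}, solve on $\Sigma$
$$-Lv+\sum_{\rm old}\mu_\iota Z_\iota=\tfrac12(F_+-F_-),\qquad2\int_\Sigma vZ_\iota=z_\iota,\qquad-L\phi=\tfrac12(F_++F_-),$$
with $\phi$ satisfying \eqref{lm}. On the two sheets take $\phi\pm v$. Near $p_j$ this equals
$$\dot a_j\big(\log(2d/t_j)-1\big)\pm v(p_j)+O(d).$$
So for $d$ comparable to $t^{1/2}$ it agrees, up to $O(t^{1/2})$ in scale invariant $W^{2,4}$, with the solution $-\dot a_jV(s)+v(p_j)\tanh s$ of $L_0w=0$. We join the two there with a cut-off. This radial function does not affect the new constraints on the exact catenoid. By \eqref{c1} and \eqref{c2}, all errors are $O(t^{1/3})$.
\end{proof}

On the ball of radius $t^{3/2}$ in the variables $(w,\mu)$, the left-hand sides of \eqref{eq} for the normal graph of $w$ over $S$ have second derivative $O(t^{-1})$. This follows by scaling, because $\rho'\ge t/2$ and the equation is quasilinear. By \eqref{err}, Lemma \ref{inv} and the contraction principle, \eqref{eq} has a locally unique solution $\Sigma'$, with
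\begin{equation}\label{sol}
\|w\|_{X'}+|\mu|\lesssim t^{5/3}.
\end{equation}
Elliptic regularity gives the same bound for the higher scale invariant derivatives of $w$. The implicit function theorem gives smoothness on $P'$. The three conclusions listed in Theorem \ref{step} are now clear. It remains to check that we have a stage.

\medskip
{\bf (S1)--(S4).} Differentiate \eqref{eq} for $\Sigma$ in $\xi$. By (S1), (S2) and elliptic regularity, the normal velocity of $\Sigma$ and its derivatives are $O(1)$. Hence the first derivatives of $\varrho_i$, of the new centers and of the new frames are $O(1)$. The rest of (S1) follows from \eqref{poles} and \eqref{sol}. Since $\mathcal P_{\Sigma'}-\mathcal P_S=O(t^{2/3})$, (S2) holds.

Away from the new necks, the two new sheets are $\gtrsim t\lx$ apart, and they lie well inside the old tube. Each number $g_1$ is replaced by the pair $g_1\pm mt\gamma\gamma_k$. In $B(p_j,t^{3/4})$, the surface $\Sigma'$ differs from the catenoid of waist $t_j$ by $O(\rho'^2+t^{5/3})$. These facts and \eqref{exp} give (S3) and (S4), with $\varrho_j't=t_j+O(t^{5/3})$.

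\medskip
{\bf (S5).} Put $\omega'=u/t$ on both sheets, and join it to $\varrho'_jW(|s|)$ on $T'\le|s|\le T'+1$. There $d$ is comparable to $t^{4/5}$, and the two functions differ by $O(t^{1/5})$, by \eqref{exp} and the expansion of $W$. With \eqref{c2} we get $\|L'\omega'\|_{Y'}\lesssim t^{1/5}$. So (S5) holds, with $\gamma_{k+1}=m\gamma\gamma_k$.

\medskip
{\bf (S6).} Let $f_j$ be the part of $f'$ belonging to the new neck $j$. By the first variation under translations, $\int_{\Sigma'}Df_j$ is the flux of the conormal through the two curves lying over the circle $|z|=t^{1/2}$ of $T_{p_j}\Sigma$. For a Euclidean graph $g$, the horizontal flux is
$$\oint\Big(\tfrac12|\nabla g|^2n-(\partial_ng)\nabla g+O(|\nabla g|^4)\Big),\qquad n=z/|z| .$$
Let $g_0$ be the graph function of $\Sigma$. On the circle $|\nabla g_0|\lesssim t^{1/2}$, and by \eqref{exp} and \eqref{sol} the two sheets have gradients
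$$\nabla g_0\pm\big(t_jn/|z|+b_j\big)+O(t^{7/6}).$$
When the two fluxes are added, the products of $\nabla g_0$ with the middle term cancel. The graph of $g_0$ is a minimal disk, so it has zero flux. Hence the horizontal part of $\int_{\Sigma'}Df_j$ is $-4\pi t_jb_j+O(t^{13/6})$.

A variation $\dot y$ moves $p_j$ horizontally and does not change the old $\psi_\iota$. The rotation of the new frames contributes $O(t^{8/3})$ to $\Omega'$. So
$$\Omega'(\dot y)=4\pi(mt)^2\,\F(U)[\dot y]+O(t^{13/6}),$$
and Proposition \ref{signs} gives the condition on the new faces. In the old directions $\Omega'=2\Omega+O(t)$, which gives it on the old faces.

Finally, $M'$ is square and block triangular, with entries $O(1)$. Its old diagonal block is $2M+O(t)$. Its new diagonal block is $-k_1\langle\dot p_j,e_j^a\rangle+O(t^{1/2})$, where $k_1$ is computed for the dilation factor of the neck $j$. By \eqref{poles}, this block has inverse $O(1)$. This completes the proof of Theorem \ref{step}. \qed

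\section{On two conjectures of Meeks, P\'erez and Ros}

\begin{theorem}\label{main}
For every $p>1$ there are a Cantor set $\mathcal S\subset\R^3$ and a non-empty minimal lamination $\mathcal L$ of $\R^3\setminus\mathcal S$ such that
\begin{itemize}
\item $\mathcal S$ has zero Hausdorff measure for the gauge $(\log 1/r)^{-p}$, and so it has dimension zero;
\item every leaf is embedded, two-sided, stable and complete outside $\mathcal S$;
\item every leaf has unbounded curvature near every point of $\mathcal S$.
\end{itemize}
\end{theorem}

\begin{proof}
Choose $N$ with $N/(N-1)<p$, and construct stages of all orders by Theorem \ref{step}. By Proposition \ref{minimal}, the stage of order $K$ has a parameter at which the multipliers vanish. At its projection to the stage of order $k\le K$, the multipliers are at most $2\tau_{k+1}^{3/2}$. The parameter spaces are compact, so a diagonal argument gives one compatible sequence of parameters for which this bound holds for every $k$. Let $\Sigma_k$ be the corresponding surfaces. Their functions $f$ tend to zero in $C^2$.

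\medskip
{\bf The singular set.} By (S1),
$$\mathcal S=\bigcap_k\bigcup_{j\in J_k}\overline B(x_j,3\tau_k)$$
is a Cantor set. We have $\#J_k=2^km_1\cdots m_k\le2^km_k^{N/(N-1)}$ and $\log(1/\tau_k)\ge cm_k$. Hence $\#J_k\,(\log1/\tau_k)^{-p}\to0$, which is the first assertion.

\medskip
{\bf The lamination.} Let $\Sigma_k^\circ$ be $\Sigma_k$ minus the closed balls of radius $3\tau_{k+1}^{1/10}$ about the centers of $J_{k+1}$. It is connected, because these balls are disjoint and each meets $\Sigma_k$ in a disk. Choose one of the two graphs of Theorem \ref{step} at each later step. This gives maps $\Sigma_k^\circ\to\Sigma_h$ for all $h>k$. They are well defined, since they move points by at most $2\tau_{k+1}^{1/2}\lx$, while all later centers lie within $3\tau_{k+1}$ of the centers of $J_{k+1}$.

The derivatives of the normal of $\Sigma_h$ are at most $\tau_h^{-C}$. So these maps converge locally in $C^2$, and the limit differs from the inclusion by at most $\tau_{k+1}^{1/3}\lx$ in $C^2$. Its image is a minimal normal graph over a domain of $\Sigma_k$, and it depends continuously on the sequence of choices.

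Different sequences give disjoint graphs. Indeed, if they first differ at the step $h$, the two sheets of $\Sigma_h$ are at least $\tau_h^2\lx$ apart, whereas all later displacements add up to at most $2\tau_{h+1}^{1/2}\lx$.

Let $\mathcal L$ be the set of limit points of the $\Sigma_h$ in $\R^3\setminus\mathcal S$. It is relatively closed. Outside the balls of radius $4\tau_{k+1}^{1/10}$ it is exactly the union of the above graphs, and these regions exhaust $\R^3\setminus\mathcal S$. So $\mathcal L$ is a minimal lamination. Its leaves are therefore embedded and complete outside $\mathcal S$.

\medskip
{\bf Stability.} A compact connected domain $D$ of a leaf lies, for every large $k$, in one of the graphs over $\Sigma_k^\circ$. So the leaf is two-sided. The operator $L$ of $\Sigma_k$ has a positive solution on $\Sigma_k^\circ$, and hence its index form is non-negative there. Transplanted to $D$, these forms converge to $\int|\nabla\phi|^2-|A|^2\phi^2$. Thus $D$ is stable.

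\medskip
{\bf Curvature.} For every large $k$, a given leaf contains a whole graph over $\Sigma_k^\circ$. The set $\Sigma_k^\circ$ contains the waist of every neck $j\in J_k$. By (S4), the leaf has a point in $B(x_j,2\tau_k)$ at which $|A|\ge1/\tau_k$. This proves the last assertion.
\end{proof}

The leaves of a minimal lamination have locally bounded curvature, so $\mathcal L$ extends across no point of $\mathcal S$. This disproves the first conjecture of the Introduction. Any leaf of $\mathcal L$ disproves the second.

\begin{remark}
The set $\mathcal S$ is uncountable, and the leaves are not proper and do not have locally finite area in $\R^3$. This agrees with the positive results of \cite{MPR} and \cite{W}. Theorem \ref{main} does not decide the Gulliver--Lawson conjecture on isolated singularities of properly embedded minimal surfaces.
\end{remark}

\end{document}
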